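# Ferromagnetic long range order for dipolar films

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study classical Heisenberg spins on the square lattice, coupled by an isotropic ferromagnetic exchange and by the full dipole–dipole interaction. For every sufficiently weak dipolar coupling we prove spontaneous magnetization at low temperature, as predicted by Maleev in 1976. The periodic state splits into four pure phases, magnetized along the lattice axes, and spin wave theory gives their magnetization to first order in the temperature. The proof does not use reflection positivity. It combines a change of variables, which turns spin wave entropy into energy, with a multiscale Peierls argument.

## I. Introduction

A monolayer of spins with isotropic short range exchange cannot be a ferromagnet. This is the Mermin–Wagner theorem, and for the classical Heisenberg model recent preprints even establish exponential decay of correlations at all temperatures [1, 2]. An easy-plane anisotropy gives only power law decay [3]. Real spins, however, are also magnetic dipoles. Maleev [4] observed that the dipolar interaction, however weak, removes the infrared divergence of spin wave theory, and predicted that it stabilizes in-plane ferromagnetism. This mechanism is a standard part of the theory of magnetic films [5]. The harmonic calculation does not settle the matter. Its anharmonic corrections are relevant at long distances [6], and thermal fluctuations generate a fourfold anisotropy which the ground states do not have [7].

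The rigorous results closest to this problem concern other kinds of order. Fröhlich and Spencer [8] treated discrete lattice dipoles. Giuliani [9] proved staggered order for continuous dipoles in three or more dimensions, and Giuliani, Lebowitz and Lieb [10] constructed striped ground states of films. These works rely on reflection positivity, as do the proofs of entropic selection in [11, 12]. The dipolar interaction is positive for a reflection that reverses the tangential spin components, whereas the exchange is positive for one that preserves them. The method therefore does not apply to their sum. Nor is the dipolar term a harmless perturbation: for Ising spins normal to the film it destroys the magnetization at every temperature [13].

Here we prove Maleev's prediction for classical spins, identify the easy axes, and compute the leading thermal correction to the magnetization. We know of no earlier proof of ferromagnetism in this model.

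Several known ideas enter. The clusters of defects are of the multiscale type introduced in [14]. The induction on their size follows the spirit of Zahradník's version of Pirogov–Sinai theory [15], with a contraction argument of Dobrushin–Shlosman type [16] in place of a cluster expansion. We also use Shearer's inequality [17], displacement convexity [18] in the "above tangent" form of [19], and the Brascamp–Lieb inequality [20]. The sign of the anisotropy follows from an inequality of Regev and Stephens-Davidowitz [21].

## II. Main results

Let $\Lambda=(\mathbb Z/n\mathbb Z)^2$, with the lattice lying in the horizontal plane of $\mathbb R^3$. For unit vectors $S_x\in\mathbb R^3$, set

$$H=\frac12\sum_{\langle xy\rangle}|S_x-S_y|^2+\frac g2\sum_{x,y}S_x\cdot W(x-y)S_y,\qquad W(x)=\frac1{|x|^3}-\frac{3xx^T}{|x|^5}.\tag{2.1}$$

The first sum is over nearest neighbor bonds. The kernel $W$ is set to zero at the origin and then periodized. Let $\langle\cdot\rangle_{\beta,\Lambda}$ be the Gibbs state with uniform a priori measure.

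Up to a constant, $H=\frac12\langle S,AS\rangle$, where $A$ is the Fourier multiplier

$$A(k)=\varepsilon(k)+g\Big(\hat W(k)+\frac12\sum_{x\ne0}|x|^{-3}\Big),\qquad \varepsilon(k)=4-2\cos k_1-2\cos k_2 .$$

It has an in-plane block $A^\parallel$ and a vertical entry $A^\perp$. Put

$$e(\alpha)=(\cos\alpha,\sin\alpha),\qquad \omega_\alpha(k)=e'(\alpha)\cdot A^\parallel(k)e'(\alpha).$$

For $q\in\mathbb Z_4$ let $\alpha_q=q\pi/2$ and $u_q=e(\alpha_q)$. The symbol $\int$ denotes the normalized integral over $k\in[-\pi,\pi]^2$.

**Theorem 1 (Ferromagnetic long range order).** *There is $g_0>0$ such that, for $0<g\le g_0$ and $\beta\ge\beta_0(g)$,*

$$\liminf_{n\to\infty}\frac1{|\Lambda|^2}\sum_{x,y}\langle S_x\cdot S_y\rangle_{\beta,\Lambda}\ge1-\frac{C(g)}\beta>0 .\tag{2.2}$$

*Every weak limit point of $\langle\cdot\rangle_{\beta,\Lambda}$ is the uniform mixture of four translation invariant, mixing Gibbs states $\langle\cdot\rangle^{(q)}_\beta$. They satisfy $\langle S_x\rangle^{(q)}_\beta=m\,u_q$, where, as $\beta\to\infty$,*

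$$m=1-\frac1{2\beta}\int\Big(\frac1{\omega_0}+\frac1{A^\perp}\Big)+o(\beta^{-1}).\tag{2.3}$$

*The integral is finite.*

In particular, the pressure is not differentiable in an in-plane magnetic field at zero field. All constant in-plane configurations are ground states, so the four directions are selected by entropy. The same proof, with the vertical component deleted, covers plane rotators. The smallness of $g$ is used only in Section III.A. We do not obtain a realistic estimate of the critical temperature.

The phases $u_0$ and $u_1$ are related by a rotation of both spins and lattice, so a droplet cannot be removed by transforming its spins. We will instead compare a configuration containing droplets with four independent pure phases. Since the interaction across a domain wall diverges logarithmically per unit length, this comparison needs decay of correlations. The decay and the Peierls bound are proved together, by induction on the scale.

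## III. Proof of Theorem 1

### A. Spin waves

By Poisson summation, $A$ is smooth for $k\neq0$. Near the origin, $A^\parallel-2\pi g\,kk^T/|k|$ and $A^\perp+2\pi g|k|$ are smooth and even. Moreover $A^\parallel(0)=0$ and $A^\perp(0)=\frac32g\sum_{x\ne0}|x|^{-3}$. Hence, for small $g$,

$$A^\parallel=\varepsilon+2\pi g\frac{kk^T}{|k|}+O(g\varepsilon),\qquad A^\perp\ge cg .\tag{3.1}$$

Thus $T=(A^\parallel-\varepsilon/2)^{1/2}$ is well defined. Polar coordinates give Maleev's estimate

$$\int_{|k|<s}\frac1{|k|^2+k_2^2/|k|}\le Cs^{1/2}.\tag{3.2}$$

**Lemma 1.** *For small $g$, the function $f(\alpha)=\frac12\int\log\omega_\alpha$ is $C^2$, its minimizers are exactly the $\alpha_q$, and $f''(\alpha_q)>0$.*

*Proof.* Positivity of $A^\parallel$ gives $|\partial_\alpha\omega_\alpha|^2\le C|k|\omega_\alpha$. So the first two derivatives of $\log\omega_\alpha$ are $O(1/|k|)$, and $f$ is $C^2$. By symmetry, $f$ is even and has period $\pi/2$.

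Let $\tau=e\cdot A^\parallel e'/(\det A^\parallel)^{1/2}$. Since $\omega_\alpha\omega_{\alpha+\pi/2}=(1+\tau^2)\det A^\parallel$,

$$f''=\frac14\int\partial_\alpha^2\log(1+\tau^2).$$

Define $\tau^\circ$ in the same way from the matrix $|k|^2+2\pi g\,kk^T/|k|$. Its contribution to this integral over any disc centered at the origin vanishes, by rotation invariance.

Both $\tau$ and $\tau^\circ$ are sinusoids in $2\alpha$. The amplitude of $\tau^\circ$ is of order $g(|k|^2+g|k|)^{-1/2}$, and that of $\tau-\tau^\circ$ is smaller by a factor $O(|k|+g)$. The two integrands therefore differ by $O(g^2|k|^{-3/2})$, uniformly in $g$. By dominated convergence, uniformly in $\alpha$,

$$\lim_{g\to0}\frac{f''(\alpha)}{g^2}=\frac92I\cos4\alpha,\qquad I=\mathrm{p.v.}\!\int\frac{\mathsf D(k)^2}{\varepsilon(k)^2},\qquad \mathsf D(k)=\sum_{x\ne0}e^{ikx}\frac{(x_1+ix_2)^2}{|x|^5}.\tag{3.3}$$

Appendix A shows that $I>0$. Since $f'(0)=f'(\pi/4)=0$, the lemma follows. ∎

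From now on $g$ is fixed, $\beta$ is large, and $n$ is large depending on $\beta$. Constants, including those implicit in $\lesssim$, may depend on $g$. We set

$$L=\log\beta,\quad \ell=L^{50},\quad\delta=L^2\beta^{-1/2},\quad M=\beta^3,\quad M_1=M^{80},\quad M_2=M_1^3 .$$

The letter $P$ stands for a fixed power of $L$, which may change from line to line. A quantity is *negligible* if it is $O(\beta^{-5000})$. An event is *overwhelming* if its complement has negligible probability. Lattice distances are in the sup norm, $\Box(x,r)$ is the ball of radius $r$ about $x$, and $\|\cdot\|$ is the $\ell^2$ norm.

### B. A change of variables

Write $S_x=(\sqrt{1-z_x^2}\,e(\theta_x),z_x)$. The a priori measure is proportional to $d\theta_x\,dz_x$. Differences of angles are measured on the circle. Put

$$\xi_x=|z_x|+\sum_{y\sim x}|\theta_y-\theta_x|,\qquad [a]_x=\sum_y(1+|x-y|)^{-10^6}|a_y| .$$

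A translation covariant family $F_x$ is *local* if it is smooth in the variables $\theta_y$ and $\arcsin z_y$, and if, for all $i,s\geq0$,

$$|\partial_{y_1}\cdots\partial_{y_i}F_x|\le P\prod_{a=1}^i(1+|x-y_a|)^{-s},$$

with $P$ depending on $i,s$. It has *order* $h$ if its derivatives of order less than $h$ vanish whenever $\theta$ is constant and $z=0$.

Let $(v,v')$ be a variation of $(\theta,z)$, with $|z|\le1/2$ on the support of $v'$. Split $v$ into the constant $v_x$ and the remainder. Since a global rotation preserves the order, Taylor's formula gives, for $F$ of order $h$,

$$|D^i_{(v,v')}F_x|\le P\sum_{a=0}^i|v_x|^{i-a}\,\big[|\nabla v|+|v'|\big]_x^a\,[\xi]_x^{(h-a)_+}.\tag{3.4}$$

Choose smooth functions $\chi_0,\chi_1,\chi_2$ of $\ell|k|$ whose squares sum to one. We require $\chi_0=1$ near zero, $\chi_0=0$ for $\ell|k|\ge1$, $\chi_2=0$ for $\ell|k|\le2$, and $\chi_2=1$ for $\ell|k|\ge4$. Define

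$$B=(1-\chi_2^2)T^2,\qquad K=\chi_1T,\qquad\tilde\omega_\alpha=\frac\varepsilon2+e'(\alpha)\cdot Be'(\alpha),\qquad m_\alpha=\Big(\frac{\tilde\omega_\alpha}{\omega_\alpha}\Big)^{1/2},$$

and $\mathbf B=B\oplus A^\perp$. Note that $c\ell^{-1/2}\le m_\alpha\le1$, and that $m_\alpha=1$ for $\ell|k|\le2$.

We will multiply the spin waves by $m_\alpha$, where $\alpha$ is the local direction. The energy of the short waves then no longer depends on $\alpha$, and the Jacobian produces $f$.

**Lemma 2.** *There is a diffeomorphism $\Phi$ of $(\mathbb R/2\pi\mathbb Z)^\Lambda$, commuting with the symmetries of $H$, whose derivative at the constant configuration $\alpha$ is $m_\alpha$. Both $\Phi-\mathrm{id}$ and $\Phi^{-1}-\mathrm{id}$ are local of order 1. The new Hamiltonian $\mathcal H(\theta,z)=\beta H(\Phi(\theta),z)-\log\det D\Phi$ has the form*

$$\mathcal H=\sum_x\Big(\frac\beta4|\nabla e(\theta)|_x^2+f_\ell(\theta_x)+\beta R_x+R'_x\Big)+\frac\beta2\langle Y,\mathbf BY\rangle,\qquad Y=(e(\theta)+Q,\,z).\tag{3.5}$$

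*Here $R',Q,R$ are local of orders $1,2,3$. The function $f_\ell$ has the symmetries of $f$, and tends to $f$ in $C^2$ modulo constants. Moreover, there are local functions $E_x\ge0$ and $\mathcal J_x$ of order 2 such that*

$$\tfrac14|\nabla e(\theta)|_x^2+\tfrac12|KY|_x^2+R_x=E_x-\operatorname{div}\mathcal J_x,\qquad \xi_x^2\le P[E+z^2]_x .\tag{3.6}$$

*The operator $K$ acts on the in-plane part of $Y$.*

*Proof.* The multiplier

$$(1-m_\alpha)^{1/2}=\chi_2\Big(\frac{\omega_\alpha-\varepsilon/2}{\omega_\alpha(1+m_\alpha)}\Big)^{1/2}$$

is smooth, with derivatives bounded by powers of $\ell$. Let $\mathsf k_\alpha$ be its kernel. Set

$$a_x=\sum_y\mathsf k_{\theta_x}(x-y)\sin(\theta_y-\theta_x),\qquad \vartheta_x=\vartheta\Big(\ell_2\sum_{|y-x|\le\ell_1}|e(\theta_y)-e(\theta_x)|^2\Big),$$

$$\Psi=\sum_x\vartheta_x\,\ell_3^{-2}h(\ell_3a_x),\qquad\Phi=\mathrm{id}-\operatorname{grad}\Psi .$$

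Here $0\le\vartheta\le1$ is a smooth compactly supported cutoff, equal to one near zero. The smooth even function $h$ has bounded derivative, satisfies $0\le h''\le1$, and equals $t^2/2$ near zero. The numbers $\ell_1,\ell_2,\ell_3$ are successively chosen large powers of $\ell$.

For large $\ell_3$, the Hessian of $\Psi$ equals $\sum_x\vartheta_xh''(\ell_3a_x)(D_va_x)^2$, up to $\ell^{-1}\|v\|^2$. Where $\vartheta_x\ne0$, the angle is almost constant on $\Box(x,\ell_1)$. Write the sum as an average of sums over squares of side $\ell_1$. In each square that contributes, freeze $\alpha$, truncate the kernel at distance $\ell_1^{1/2}$, and apply Plancherel's identity. This gives

$$-\ell^{-1}\le\operatorname{Hess}\Psi\le\sup(1-m_\alpha)+2\ell^{-1}\le1-c\ell^{-1/2}.$$

The lift of $\Phi$ to $\mathbb R^\Lambda$ is thus the gradient of a uniformly convex function. It commutes with translations by $2\pi\mathbb Z^\Lambda$, so $\Phi$ is a diffeomorphism. At a constant configuration, $D\Phi=m_\alpha$.

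For $0\le t\le1$, the entries of $(1-t\operatorname{Hess}\Psi)^{-1}$ decay faster than any power, with constants $P$. To see this, commute the inverse repeatedly with the distance from a fixed site. It follows that $\Phi^{-1}-\mathrm{id}$ and $(\log D\Phi)_{xx}$ are local. Hence $-(\log D\Phi)_{xx}=f_\ell(\theta_x)+R'_x$, where $f_\ell(\alpha)$ is the Riemann sum of $\frac12\int\log(\omega_\alpha/\tilde\omega_\alpha)$. The first two $\alpha$-derivatives of $\log\tilde\omega_\alpha$ are $O(1/|k|)$ and vanish for $|k|>4/\ell$. This proves the claim about $f_\ell$.

Let $\sigma=\sqrt{1-z^2}\,e(\Phi(\theta))$ be the physical in-plane spin, and put

$$E_x=\tfrac14|\nabla\sigma|^2_x+\tfrac12|\chi_2T\sigma|_x^2+\tfrac12|K\sigma|_x^2 .$$

The in-plane energy is $\sum_xE_x+\frac12\|\chi_0T\sigma\|^2$. The inequality in (3.6) follows from the first term of $E_x$ and the locality of $\Phi^{-1}-\mathrm{id}$.

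Let $Q=\tilde\chi(\sigma-e(\theta))$, where the smooth multiplier $\tilde\chi$ is one for $\ell|k|\le1$ and zero for $\ell|k|\ge2$. Since $\tilde\chi(m_\alpha-1)=0$, the function $Q$ has order 2. Also $\chi_0T\sigma=\chi_0T(e(\theta)+Q)$. So (3.5) will follow from the identity in (3.6).

Let $F_x=E_x-\frac14|\nabla e(\theta)|^2_x-\frac12|KY|_x^2$. It has order 2, and its quadratic part at a constant configuration involves only differences of angles. By polarization, up to a local function of order 3,

$$F_x=\sum_{a,b}c_{a,b}(\theta_{x+a})\,|e(\theta_{x+a})-e(\theta_{x+b})|^2,$$

with rapidly decaying coefficients $c_{a,b}=c_{b,a}$. Translating each summand by $-a$ changes it by the divergence of a local function of order 2. By the choice of $m_\alpha$, the quadratic part of $\sum_xF_x$ vanishes at each $\alpha$. This means that $\sum_ac_{a,a+y}(\alpha)=0$ for $y\ne0$. The translated summands therefore cancel. ∎

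Until Section III.H, a configuration $X=(\theta,z)$ refers to the new variables, and its weight is $e^{-\mathcal H}$. In the variables $\theta,\arcsin z$ we have the crude bounds

$$|\partial_x\mathcal H|\le\beta^2,\qquad|\partial_x\partial_y\mathcal H|\le\beta^2(1+|x-y|)^{-3}.\tag{3.7}$$

### C. Convexity

A site is *$q$-regular* if $|\theta_x-\alpha_q|\le\delta$ and $|z_x|\le\delta$. We then call $q$ its *label*. Define the quadratic form

$$\mathcal Q(v,v')=\beta\langle v,\tilde\omega_{\alpha_q}v\rangle+f''(0)\|v\|^2+\beta\langle v',A^\perp v'\rangle .$$

**Lemma 3.** *If all sites within distance $M$ of the support of $(v,v')$ are $q$-regular, then $D^2_{(v,v')}\mathcal H=(1+o(1))\,\mathcal Q(v,v')$.*

*Proof.* Take $q=0$. By (3.4), the terms $\beta R$ and $R'$, and all terms containing a derivative of $Q$, contribute $o(\mathcal Q)$.

A dyadic decomposition in $k$ gives the kernel bound $|B(x)|\lesssim(\ell+|x|)^{-3}$. Since the kernel has zero sum, for any function $a$,

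$$\|Ba\|_1\lesssim L\|\nabla a\|_1+M^{-1}\|a\|_1 .\tag{3.8}$$

As $\beta\delta^2/\ell\to0$, the term $\beta\langle e'(\theta)v,Be'(\theta)v\rangle$ equals $\beta\langle v,B_{22}v\rangle+o(\mathcal Q)$. Together with the exchange, $f_\ell$ and $A^\perp$, this accounts for $(1+o(1))\mathcal Q$.

The remaining term is $-\beta\langle BY,e(\theta)v^2\rangle$. On the support of $v$ we have $|BY|\lesssim\delta/\ell$, so $e(\theta)$ may be replaced by $u_0$. Sites farther than $M/2$ from this support contribute $O(\beta/M)\|v\|^2$. At the other sites, the in-plane part of $Y-u_0$ is $\theta u_1+O(P\delta^2)$, and (3.8) disposes of the error. It is thus enough to prove

$$\beta\delta\,\|B_{12}(v^2)\|_1=o(\mathcal Q).$$

Write $v=v_<+v_>$, splitting momenta at $|k|=\beta^{-1/5}$. By (3.1),

$$\|v_>\|\lesssim\beta^{1/5}\|\nabla v\|,\qquad\|\nabla_2v_<\|^2\lesssim\beta^{-1/5}\langle v,B_{22}v\rangle .$$

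First, $\|B_{12}(v_>^2)\|_1\lesssim\beta^{2/5}\|\nabla v\|^2$.

Second, $B_{12}$ is odd in $k_2$, so it is $\nabla_2$ composed with a kernel bounded by $C(1+|x|)^{-2}$. Hence

$$\|B_{12}(v_<^2)\|_1\lesssim L\|v\|\|\nabla_2v_<\|+M^{-1}\|v\|^2 .$$

Third, commuting $B_{12}$ with multiplication by $v_<$ gives

$$\|B_{12}(v_<v_>)\|_1\lesssim\|v\|\|B_{12}v_>\|+\big(L\|\nabla v\|+M^{-1}\|v\|\big)\|v_>\| .$$

Here $\|B_{12}v_>\|^2\lesssim\ell^{-1}\langle v,B_{22}v\rangle$, because $B_{12}^2\le B_{11}B_{22}$. Each of the three bounds, multiplied by $\beta\delta$, is $o(\mathcal Q)$. ∎

### D. Clusters

A site is *good* if it and its four neighbors are regular with the same label. Let $D_0$ be the set of the other, *bad*, sites. Put

$$d_0=M,\qquad r_j=M_1^4d_j,\qquad d_{j+1}=10r_j,\qquad p_j=\exp(-2^jL^2),$$

and let $J$ be the first index with $100r_J>n$. For $j<J$, a *cluster of level $j$* is a nonempty subset of $D_j$ of diameter at most $d_j$, at distance greater than $r_j$ from the rest of $D_j$. Removing all of them from $D_j$ gives $D_{j+1}$. The *root* of a cluster is its lexicographically first site. Its *hull* is the cluster together with the sites it encloses.

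Induction on the level gives three elementary facts.

1. Membership of a site in $D_j$ is determined by the configuration within distance $d_j/5$.
2. A cluster of level $j$ is still a cluster of level $j$ when all other bad sites are removed. Conversely, a family of such sets is the cluster decomposition of its union if any two, of levels $i\le j$, are more than $r_i$ apart.
3. Clusters can be *erased*, in increasing order of level, by filling each hull with regular values carrying the label found just outside it. Once the lower levels are erased, this label is unambiguous, because the cluster is isolated.

Write $q_j(x)$ for the label of $x\notin D_j$ after all clusters of level less than $j$ have been erased. For $j\le J$, let $\mu^j_q$ be the Gibbs measure conditioned on $D_j=\emptyset$ and $q_j\equiv q$. These four measures are translation invariant and are rotations of one another.

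For $j<J$, consider the configurations for which $D_j\cap\Box(x,r_j/2)$ is empty or is a cluster of level $j$ rooted at $x$. Two of them are in the same *$(j,x)$-class* if they agree outside $\Box(x,r_j/4)$. The *move* $(j,x)$ resamples a configuration within its class, with weight $e^{-\mathcal H}$. It fixes all configurations that belong to no such class. By facts 1 and 3, it changes neither $D_{j+1}$, nor $q_{j+1}$, nor the other clusters of level $j$.

**Proposition 4 (Peierls bound).**

*(a) For $j<J$, in every $(j,x)$-class the conditional probability of a level $j$ cluster rooted at $x$ is at most $p_j$.*

*(b) The Gibbs probability of $D_J\neq\emptyset$ is at most $p_J$.*

We argue by induction. In the next three subsections $j\le J$ is fixed, and (a) is assumed at all levels below $j$.

### E. Loss of memory

The *diffusion* on a set of sites is the Langevin dynamics for $\mathcal H$ on those of its sites that are farther than $M$ from $D_0$. These sites are called *active*. Each is reflected at the boundary of its square of regular values, so that $D_0$ and the labels are conserved.

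**Lemma 5.** *Let $F$ be local and $10M\le r\le n/10$.*

*(a) Let $\pi,\pi'$ be the Gibbs measures on the $q$-regular values in a set $\mathcal U\subset\Box(x,r)$, with two boundary conditions. Suppose that these are $q$-regular in $\Box(x,2r)$ and agree in $\Box(x,r)\setminus\mathcal U$. Then $|\pi(F_y)-\pi'(F_y)|\le M^6/r$ for $y\in\Box(x,r/4)$.*

*(b) Let $\pi$ be invariant under the diffusions and the moves of level less than $j$ that act within $\Box(x,4r+d_j)$. Suppose that, almost surely, $D_j\cap\Box(x,2r)=\emptyset$ and $q_j(x)=q$. If $0\le a\le1$ depends only on the configuration outside $\Box(x,r)$, then*

$$\big|\pi\big(a\,(F_x-\mu_q^j(F_x))\big)\big|\le M^6/r .\tag{3.9}$$

*Proof.* We begin with (b). Let $i\le j$ be the largest index with $10r_{i-1}\le r$, or zero if there is none. Consider the event that no cluster with level in $[i,j)$ has a hull meeting $\Box(x,2r)$. By the inductive hypothesis, its complement has probability at most $C\sum_{i\le l<j}r_l^2p_l\le1/r$, under both $\pi$ and $\mu^j_q$.

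Condition $a\pi$ and $\mu_q^j$ on this event. Both resulting measures are stationary for the following process: the diffusion runs on $\Box(x,r)$, and each move $(l,y)$ with $l<i$ and $y\in\Box(x,3r/4)$ occurs at a rate $c_l>0$, to be chosen. We couple two copies $X,X'$, started from these measures.

*The distance.* A site is *concordant* if it is regular with the same label in both copies, or has identical values in both. Let $\mathsf d_y=|X_y-X'_y|$ at concordant sites, and $\mathsf d_y=1$ elsewhere. Put

$$\rho(y)=(1+|y-x|/M)^{-3},\qquad\mathcal S=\sum_y\rho(y)\mathsf d_y .$$

Then $|F_x(X)-F_x(X')|\le P\mathcal S$.

Let $v=X-X'$ at the concordant sites of $\Box(x,r/2)$ that are active in both copies, and $v=0$ elsewhere. Let $\mathcal S'$ be the contribution of those other sites to $\mathcal S$. Take a partition of unity $\chi_\Box$ subordinate to squares of side $M/2$, with gradients $O(1/M)$, and set $\mathcal V=\sum_\Box\rho(\Box)\|\chi_\Box v\|$. Here $\rho(\Box)$ is the value at the center.

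Let $\gamma$ run over the clusters of either copy that have level $l<i$ and root in $\Box(x,3r/4)$. If $\gamma$ is a cluster of the same level in both copies, let $\Delta_\gamma$ be the maximum of $\mathsf d$ within distance $M$ of $\gamma$. Otherwise let $\Delta_\gamma=1$.

The label of a good site of $\Box(x,r/2)$ is $q$ unless a cluster encloses it. In that case it can be read off next to the enclosing cluster of lowest level. So every non-concordant site of $\Box(x,r/2)$ lies in the hull of some $\gamma$ with $\Delta_\gamma=1$. Evaluating $\rho(\gamma)$ at the root, we get

$$\mathcal S\lesssim M\mathcal V+\mathcal S',\qquad\mathcal S'\le\sum_\gamma r_l^6\rho(\gamma)\Delta_\gamma+CM^3/r .\tag{3.10}$$

We estimate the drift of $\mathcal W=\mathcal V+\sum_\gamma c_l^{-1}r_l^7\rho(\gamma)\Delta_\gamma$.

*The diffusion.* Use the same Brownian motions in both copies. The $\Delta_\gamma$ do not change, and reflection cannot increase $\|\chi_\Box v\|$. Write the difference of the forces as $\mathsf Hv$ plus a remainder, where $\mathsf H$ is the Hessian averaged over the segment from $X-v$ to $X$. By (3.7), the remainder contributes at most $C\beta^2\mathcal S'$ to $\dot{\mathcal V}$.

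Lemma 3 gives $\langle\chi_\Box v,\mathsf H\chi_\Box v\rangle\ge c\|\chi_\Box v\|^2$. The commutator $[\chi_\Box,\mathsf H]$, as a map into $\Box$ from a square at distance $sM$, has norm $\lesssim\beta^2LM^{-1}(1+s)^{-3}$. The commutators thus contribute $o(\mathcal V)$, and

$$\dot{\mathcal V}\le-c\mathcal V+C\beta^2\mathcal S'.$$

*The moves.* Perform each move $(l,y)$ simultaneously in the two copies. Let $\Theta_y=\sum_{y'}(1+|y-y'|)^{-3}\mathsf d_{y'}$. If $r_l^7\Theta_y\ge1$, resample independently.

Otherwise all of $\Box(y,3r_l)$ is concordant. Then either both moves are trivial, or they have the same allowed fillings. By (3.7), the ratio of the two densities is then $\exp O(r_l^7\Theta_y)$, and we use a maximal coupling.

In both cases, the probability that the fillings differ is $O(r_l^7\Theta_y)$. The probability that they differ and one of them contains a level $l$ cluster is $O(p_lr_l^7\Theta_y)$. A level $l$ cluster in identical fillings has $\Delta_\gamma=0$.

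The move deletes the old terms of $\mathcal W$ with level $l$ and root $y$, and leaves the other terms of level at least $l$ unchanged. The expected increase of $\mathcal V$ and of the lower level terms is at most $C_l\rho(y)\Theta_y$, where $C_l$ depends only on $r_l$ and $c_0,\dots,c_{l-1}$. Indeed, different fillings cause a bounded increase, while identical fillings only change the weights of differences already present nearby.

Choose successively $c_l\le2^{-l}M^{-2}/C_l$. Note that $\sum_y\rho(y)\Theta_y\lesssim\mathcal S$ and $\sum_lr_l^{14}p_l\le M^{-2}$. The moves therefore contribute at most $-\sum_\gamma r_l^7\rho(\gamma)\Delta_\gamma+CM^{-2}\mathcal S$ to the drift.

By (3.10), the total drift of $\mathcal W$ is at most $-c\mathcal S/M+C\beta^2M^3/r$. Since $\mathcal W$ is bounded, the long time average of $\mathbb E\mathcal S$ is at most $M^5/r$. The marginals are stationary, so (b) follows.

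For (a), run only the diffusion on $\mathcal U$ and center $\rho$ at $y$. Then $\mathcal S'\lesssim M^3/r$, and the same argument applies. ∎

We will often use the following consequence. Consider the Gibbs measure on the $q$-regular values in $\Box(x,M_2)$, with a boundary condition that is $q$-regular in $\Box(x,2M_2)$. Let $\psi=(\theta-\alpha_q,z)$. For each deterministic $a$ supported in $\Box(x,M_2/4)$,

$$|\langle a,\psi\rangle|\lesssim L\langle a,\mathcal Q^{-1}a\rangle^{1/2}+\beta^{-2}\|a\|_1\quad\text{with overwhelming probability.}\tag{3.11}$$

Indeed, $\psi$ has mean zero under $\mu^0_q$ by symmetry, so Lemma 5(a) bounds the mean. The Brascamp–Lieb inequality [20] says that a measure $e^{-V}$ on a convex set, with $\operatorname{Hess}V\ge t\mathcal Q$, satisfies $\operatorname{Var}\langle a,\psi\rangle\le t^{-1}\langle a,\mathcal Q^{-1}a\rangle$. Applied to exponential tilts, it gives Gaussian tails, and (3.11) follows.

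The diagonal entries of $\mathcal Q^{-1}$ are $O(L/\beta)$. So (3.11) implies that $|\psi_x|\le\delta/2$ with overwhelming probability. By the first bound in (3.7), the marginal density of either component of $\psi_x$ at $\pm\delta$ is then negligible.

### F. The Peierls bound: entropy

We prove both parts of Proposition 4 at once.

- In case (a), fix a $(j,x_0)$-class and let $\Gamma$ be its cluster. By symmetry we may assume that the label $q_j$ around $\Gamma$ is $0$. Let $Z_0$ be the weight of the part of the class with no such cluster.
- In case (b), let $j=J$ and $\Gamma=D_J$. Let $Z_0$ be the partition function of $\mu_0^J$.

**1. Coarse description.** For $i\le j$, choose a largest subset $\mathcal X_i$ of $\Gamma$ with mutual distances greater than $d_i/2$. Put $\mathcal X=\mathcal X_0$ and $N=|\mathcal X|$.

The set $\Gamma$ contains no cluster of level $i<j$. So each of its points has a companion in $\Gamma$ at a distance in $(d_i/2,\,d_i/2+r_i]$. It follows that $|\mathcal X_i|\ge2|\mathcal X_{i+1}|$. Hence $N\ge2^j$ and $|\mathcal X_i|\le2^{-i}N$.

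Every point of $\mathcal X_i$ is within $d_{i+1}/2$ of $\mathcal X_{i+1}$, and $\mathcal X_j$ lies in a fixed square of side at most $100r_j$. Choosing these sets from the top down shows that, for given $N$, the number of possible $\mathcal X$ is at most

$$\exp\Big(CN\sum_i2^{-i}\log r_i\Big)\le e^{CLN}.$$

**2. Cutting and folding.** Fix $\eta$ between $L^{-10}$ and $2L^{-10}$ such that $\pi/2$ is a multiple of $4\eta$. Call a site *mild* if its angle is within $\eta/4$ of some $\alpha_q$, and *strong* otherwise.

For $t'\in[\pi/8,3\pi/8]$, cut the circle at the four points $\alpha_q+t'$. For $x\in\Gamma$, let $q(x)$ be the index of the $\alpha_q$ lying in the same quarter as $\theta_x$. Off $\Gamma$ let $q(x)=q_j(x)$, except that in case (a) we put $q(x)=0$ outside $\Box(x_0,r_j/2)$. Let $V_q=\{x:q(x)=q\}$, and let $\Sigma$ be the set of bonds joining different sets $V_q$.

Let $\mathrm{Tri}$ be the triangular wave of period $4\eta$ which is the identity on $[-\eta,\eta]$. For $|t|\le\eta/2$ put

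$$w_x=t+\mathrm{Tri}(\theta_x-t).$$

Then $|w|\le2\eta$ and $|\nabla w|\le|\nabla\theta|$. At mild sites within distance $r_0/2$ of $\Gamma$ we have $w_x=\theta_x-\alpha_{q(x)}$.

The cuts and the turning points of this wave divide the circle into arcs. Assign to $x\in\Gamma$ the arc containing $\theta_x$, and to $x\notin\Gamma$ the arc containing $\alpha_{q(x)}$. Let $N'$ count the bonds whose ends have different arcs. All such bonds lie in $\Gamma$.

We choose $t$ and $t'$ from uniform grids of $\lceil\beta\rceil$ values. The value $t'$ minimizes $|\Sigma|$. The value $t$ minimizes the number of bonds of $\Gamma$ for which the shorter arc between the two angles contains a turning point. All ties are broken by a fixed rule.

The *data* of a configuration are $\mathcal X,t,t'$ and the assignment of arcs. For given $N,N'$ there are at most $e^{CL(N+N')}$ possibilities. Fix the data. Let $Z$ be the weight of the corresponding configurations, and let $X$ have the resulting conditional law. It suffices to prove

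$$\log(Z/Z_0)\le-cL^3(N+N').\tag{3.12}$$

Summing over the data, with $N\ge2^j$, then gives the bound $p_j$.

The sets $V_q$ are now deterministic. The law of $X$ is invariant under diffusions and lower level moves, provided in case (a) that they act within $\Box(x_0,r_j/4)$.

**3. Completion to four pure phases.** Let $U$ be the set of sites within distance $10M_2$ of $\mathcal X$. Take samples $\Omega^q$ of $\mu_q^j$, independent of each other and of $X$. Write $\mathrm{Ent}$ for differential entropy. By symmetry, the four samples have the same entropy $\mathsf s|\Lambda|$ and the same mean energy $\mathsf e|\Lambda|$.

Shearer's inequality [17] states that, if a family of sets covers each coordinate exactly $i$ times, then the entropies of its members sum to at least $i$ times the total entropy. Applied to the translates of $V_q^c$, it gives

$$\mathrm{Ent}(\Omega^q|_{V_q^c})\ge\mathsf s|V_q^c| .\tag{3.13}$$

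We now clear the neighborhood of $\mathcal X$ in each $\Omega^q$. Let $\mathcal O$ be the union, over $i<j$, of the hulls of its level $i$ clusters within distance $2r_i$ of $\mathcal X$. Replace the values in $\mathcal O$ by independent uniform $q$-regular values. The result is $q$-regular within distance $r_0$ of $\mathcal X$.

By the inductive hypothesis, $\sum_x\mathbb P(x\in\mathcal O)^{1/2}\lesssim N\sum_ir_i^3p_i^{1/2}$. So both $\mathbb E|\mathcal O|$ and the Shannon entropy of $\mathcal O$ are negligible multiples of $N$. Conditioning on $\mathcal O$ shows that the loss in (3.13) is at most this Shannon entropy plus $CL\,\mathbb E|\mathcal O|$. This is $o(N)$, and mean energies also change by $o(N)$. We keep the name $\Omega^q$ for the modified sample.

Define $X^q$ to be $\Omega^q$ on $V_q^c$, to be $X$ on $V_q\setminus U$, and to be $(\alpha_q+w,z)$ on $V_q\cap U$. On each arc the folding is an isometry. Since $\sum_q|V_q^c|=3|\Lambda|$, subadditivity and (3.13) give

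$$\mathrm{Ent}(X)\le\sum_q\mathrm{Ent}(X^q)-3\mathsf s|\Lambda|+o(N).\tag{3.14}$$

In case (a), the entropies of $X$ and $X^0$ refer to the variables in $\Box(x_0,r_j/4)$.

Let $\bar X^q$ be obtained from $X^q$ by resampling $V_q\cap U$ from the Gibbs measure on $q$-regular values. Its clusters of level less than $j$ come from $X$ or from $\Omega^q$. They satisfy the separation condition of fact 2, because a segment joining clusters of different origin crosses $\Sigma$. Thus $\bar X^0$ is one of the configurations counted by $Z_0$, and for $q\neq0$ the configuration $\bar X^q$ lies in the ensemble of $\mu_q^j$. The variational principle gives

$$\sum_q\big(\mathrm{Ent}(\bar X^q)-\mathbb E\mathcal H(\bar X^q)\big)\le\log Z_0+3(\mathsf s-\mathsf e)|\Lambda| .\tag{3.15}$$

**4. The resampled fields are typical.** Let $x$ be in or adjacent to $U$. We claim that $\bar X^q$ satisfies (3.11) at $x$. The claim is made for all $q$ if $\Box(x,2M_2)\subset U$, and for $q=q(x)$ otherwise.

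In the first case compare with $\Omega^q$, which with overwhelming probability was not modified near $x$. In the second case $\Box(x,2M_2)$ avoids $\Gamma$, and we compare with $X$. The comparison field satisfies (3.11), and agrees with $\bar X^q$ in $\Box(x,M_2)$ outside $\mathcal U=\Box(x,M_2)\cap V_q\cap U$.

Condition both fields on their values outside $\mathcal U$. By Lemma 5(a), the two conditional means of $\langle a,\psi\rangle$ differ by at most $\beta^{-2}\|a\|_1$. By Lemma 3, each functional has Gaussian tails about its conditional mean, with variance $\lesssim\langle a,\mathcal Q^{-1}a\rangle$. This proves the claim.

**5. Transport.** Given their common values outside $V_q\cap U$, couple $\bar X^q$ and $X^q$ optimally for the quadratic cost. Put $v^q=X^q-\bar X^q$. By McCann's theorem [18], the conditional entropy of $\bar X^q+sv^q$ is concave in $s\in[0,1]$.

This interpolation stays in the product of regular squares, except that at sites within $M$ of $\mathcal X$ the half-width $\delta$ must be increased to $\delta+2s$. Its entropy minus its mean energy is at most the logarithm of the partition function of the enlarged product. Equality holds at $s=0$.

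Differentiate at $s=0$ and average over the conditioning. The derivative of the logarithm is twice a sum of marginal densities at $\pm\delta$, and these are negligible by step 4. Therefore

$$\mathrm{Ent}(X^q)\le\mathrm{Ent}(\bar X^q)+\mathbb E\,D\mathcal H(\bar X^q)v^q+o(N).\tag{3.16}$$

Let $h^q_x$ be a translation covariant density for $\mathcal H$, to be specified below. Define

$$\mathcal D=\mathcal H(X)+\sum_q\sum_{x\notin V_q}h_x^q(\Omega^q)-\sum_q\Big(\mathcal H(\bar X^q)+D\mathcal H(\bar X^q)v^q\Big).$$

The middle term has mean $3\mathsf e|\Lambda|+o(N)$. Since $\log Z=\mathrm{Ent}(X)-\mathbb E\mathcal H(X)$, equations (3.14)–(3.16) give

$$\log(Z/Z_0)\le-\mathbb E\mathcal D+o(N).\tag{3.17}$$

### G. The Peierls bound: energy

Let $\chi_f$ be a smooth radial cutoff to $|k|\le1/M_1$. Split $\mathbf B$ into a far part and a near part,

$$\mathbf B_f=\chi_f(\mathbf B-\mathbf B(0)),\qquad\mathbf B_n=\mathbf B-\mathbf B_f .$$

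The kernel of $\mathbf B_f$ has zero sum and is $O((M_1+|x|)^{-3})$. The kernel of $\mathbf B_n$ is $O((1+|x|)^{-3})$ and decays rapidly beyond $M_1$. The in-plane block of $\mathbf B_f$ is nonnegative, and $\mathbf B_n\ge K^2\oplus c$.

By symmetry, $\mu_q^j(Y_x)=\bar mu_q$ for some $\bar m$. We take $h_x^q$ to be the summand in (3.5), plus

$$\tfrac\beta2(Y_x-u_q)\cdot(\mathbf B_nY)_x+\tfrac\beta2(Y_x-\bar mu_q)\cdot(\mathbf B_fY)_x .$$

Accordingly, $\mathcal D$ has a local part, a near part $\mathcal D_n$ and a far part $\mathcal D_f$.

**1. The cost.** Near $U$, write $\alpha_{q(x)}+\varphi_x$ for the angle of $\bar X^{q(x)}$ at $x$, and let $\lambda_x$ be its distance from $\theta_x$. Put $(v_x,v'_x)=v_x^{q(x)}$, so that $v=w-\varphi$. For a bond touching $U$, set

$$\kappa^2=|\nabla\theta|^2-|\nabla w|^2+|\nabla v|^2,$$

and set $\kappa=0$ on the other bonds. For a site, let $\kappa_x^2$ be $(v_x')^2$ plus the sum of $\kappa^2$ over its bonds. Outside $U$, the fields $v,v',\lambda$ vanish. Near $U$,

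$$|\nabla v|\le\kappa,\qquad\xi(X)\lesssim\kappa+\delta,\qquad\kappa\lesssim\xi(X)+\delta,\qquad|v|\lesssim\min(\lambda,\eta).$$

Let $\mathcal L=\{x:\kappa_x>\beta^{-1/20}\}$ and $b=\beta^{1/100}$. Let $\mathcal Z$ be the $4b$-neighborhood of $\mathcal L$. The *cost* is

$$\mathcal K=\sum_x\lambda_x^2+\beta\sum_{x\notin\mathcal Z}\kappa_x^2+\beta^{199/200}\sum_{x\in\mathcal Z}\kappa_x^2 .$$

There are at most $C\eta^{-2}\mathcal K$ strong sites in $U$, and

$$|\mathcal Z|\le\beta^{-4/5}\mathcal K,\qquad\beta\|\kappa\|^2\le\beta^{1/200}\mathcal K,\qquad|\Sigma|\lesssim\delta\mathcal K,\qquad N'\lesssim\eta^{-3}\delta\mathcal K .\tag{3.18}$$

The first two bounds follow from the definitions. For the third, average over $t'$. A bond crosses a cut for a fraction $O(\kappa+\delta)$ of the values. Outside $\mathcal Z$, it can do so only if $\lambda\ge c$ at its ends, and there are $O(\mathcal K)$ such bonds. The Cauchy–Schwarz inequality concludes. The last bound follows in the same way by averaging over $t$. The fraction is then $O((\kappa+\delta)/\eta)$, and one end must be strong.

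Next we show that

$$\mathbb E\mathcal K\ge cL^3N.\tag{3.19}$$

The balls $\Box(x,2\beta)$, $x\in\mathcal X$, are disjoint, so we consider one of them. If it meets $\mathcal L$, it carries a cost much larger than $L^3$. Otherwise $x$ or a neighbor is a nonregular site $y$.

With overwhelming probability, both components of $\bar X^{q(y)}_y$ are within $\delta/2$ of $(\alpha_{q(y)},0)$. If $|z_y|>\delta$, then $\beta(v'_y)^2\ge L^4/4$. If not, and $y$ is mild, then $|v_y|\ge\delta/2$. The two-dimensional Sobolev inequality

$$\beta v_y^2\lesssim L\sum_{\Box(y,\sqrt\beta)}\big(\beta|\nabla v|^2+v^2\big)$$

then gives a cost at least $cL^3$. Finally, suppose $y$ is strong. Either all of $\Box(y,\beta)$ is strong, which costs $c\beta^2\eta^2$, or it contains a mild site next to a strong one. At that mild site $|v|\ge\eta/8$, and the Sobolev inequality applies there. This proves (3.19).

Call an error *harmless* if its expectation is $o(\mathbb E\mathcal K)$. By (3.18) and (3.19), errors of size $N$, $P|\Sigma|$, $P\beta\delta|\mathcal Z|$ and $\beta\delta\eta L|\Sigma|$ are harmless. We will show that $\mathcal D\ge c\mathcal K$ up to harmless errors. Then (3.12) follows from (3.17)–(3.19).

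**2. The far part.** The tangent approximation at $\bar X^q$ can be replaced by the far energy of $X^q$. The error is at most $\beta PM_1^{-1}(\|v\|^2+\|v'\|^2)$.

We next replace $Y(X^q)$ by $Y(X)$ on $V_q$ and by $Y(\Omega^q)$ on $V_q^c$. This changes $Y$ by at most $PM^2N$ in $\ell^1$, and hence the far energy by $o(N)$. At the same price we undo the modification of $\Omega^q$.

Put $u(x)=u_{q(x)}$, $\tilde Y=Y(X)-\bar mu$ and $\tilde Y^q=Y(\Omega^q)-\bar mu_q$. Expand $\mathcal D_f$ in these fields. The term $\frac\beta2\bar m^2\langle u,\mathbf B_fu\rangle$ is nonnegative, and we drop it. The mixed term is

$$\beta\bar m\sum_{x,y}\tilde Y_x\cdot\mathbf B_f(x-y)(u(y)-u(x)).$$

The quadratic terms with $q(x)=q(y)$ cancel. What remains is a sum over pairs with $q(x)\ne q(y)$. Each of its terms is $\beta\mathbf B_f(x-y)$ times $\tilde Y_x$ or $\tilde Y^q_x$, times a bounded local function at $y$.

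Consider the pairs at distance of order $r$, with $r$ dyadic. There are $O(r^3|\Sigma|)$ of them, and $|\Sigma|\lesssim M^2N$.

- Pairs with $r\le M_1^{1/2}$ contribute at most $\beta PM_1^{-3/2}|\Sigma|$ in total.
- In case (a), each pair has an end in $V_0^c$, and $|V_0^c|\lesssim d_j|\Sigma|$. So the pairs at distance greater than $r_j/10$ contribute at most $\beta P|\Sigma|d_j/r_j$.
- For each other $r$, the pairs with $x$ within $4r^{1/4}$ of $\mathcal X$ contribute at most $\beta PNr^{-1/2}$.
- To the remaining pairs we apply (3.9), with radius $r^{1/4}$. The dependence of the function at $y$ on $\Box(x,r^{1/4})$ is at most $P/r$, by locality. These pairs contribute at most $\beta PM^6r^{-1/4}|\Sigma|$ in expectation.

After summing over dyadic $r$, all these contributions are $o(N)$. Thus $\mathcal D_f\ge0$ up to harmless errors.

**3. Taylor remainders.** Choose $0\le\zeta\le1$, equal to one within distance $b$ of $\mathcal L$ and to zero beyond $2b$, with $|\nabla\zeta|\lesssim1/b$. For $F=\beta R$, $R'$ or $\beta\delta Q$, we claim that

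$$\sum_q\sum_{x\in V_q}\big|F_x(X)-F_x(\bar X^q)-DF_x(\bar X^q)v^q\big|\tag{3.20}$$

is harmless. When $F=\beta R$, the claim is made with $F_x(X)$ multiplied by $1-\zeta_x$.

Tails of local functions beyond distance $b$ contribute $o(N)$, so only sites near $U$ matter. Suppose that $\Box(x,4b)$ contains no strong site and no site of $\mathcal L$. Then it contains no bond of $\Sigma$, and $X=\bar X^q+v^q$ there. By (3.4), the summand is at most

$$P\big(\delta\lambda_x^2+\lambda_x[\kappa]_x+\beta^{19/20}[\kappa]_x^2\big).$$

There are at most $Pb^2\mathcal K$ other sites. For these we bound the three terms separately, and obtain

$$P\big(\delta+[\kappa]_x+[1_\Sigma]_x+\beta^{19/20}[\kappa]_x^2\big).$$

Here we used that $[\kappa]_x\lesssim\beta^{-1/20}$ wherever $\zeta_x<1$. Both bounds sum to $o(\mathcal K)$, by (3.18) and the Cauchy–Schwarz inequality.

The analogous sum over $x\notin V_q$, with $\Omega^q$ in place of $X$, has summands at most $P[1_{V_q}]_x$, up to the same tails. It is therefore at most $P|\Sigma|+o(N)$.

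**4. The near part.** For $x\in V_q$, define the fields

$$s_x=Y_x(\bar X^q)-u_q,\qquad \dot s_x=DY_x(\bar X^q)v^q .$$

Within distance $M_2$ of $U$ we have $|s|\lesssim\delta$ and $|\dot s|\lesssim\eta+\kappa$. On $V_q^c$, both $Y(\Omega^q)-Y(\bar X^q)$ and $DY(\bar X^q)v^q$ are $O(P\delta[1_{V_q}])$, up to tails. Cancelling the terms with both ends in the same set $V_q$, we find

$$\mathcal D_n=\tfrac\beta2\langle Y(X),\mathbf B_nY(X)\rangle-\tfrac\beta2\langle s,\mathbf B_ns\rangle-\beta\langle s,\mathbf B_n\dot s\rangle+\text{error},$$

$$|\text{error}|\lesssim N+P|\Sigma|+\beta\delta\sum_{q(x)\ne q(y)}|\mathbf B_n(x-y)|(\eta+\kappa_y).$$

Since $\sum_{q(x)\ne q(y)}|\mathbf B_n(x-y)|\lesssim L|\Sigma|$, the last term is $\lesssim\beta\delta\eta L|\Sigma|+\beta\delta(L|\Sigma|)^{1/2}\|\kappa\|$. This is harmless. The main term equals

$$\tfrac\beta2\langle Y(X)-s,\mathbf B_n(Y(X)-s)\rangle+\beta\langle s,\mathbf B_n(Y(X)-s-\dot s)\rangle .\tag{3.21}$$

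We show that the second term of (3.21) is harmless. The field $Y(X)-s-\dot s$ has no vertical component. The contribution of $Q$ to it is covered by (3.20). The rest of it is

$$\Xi=e(\theta)-\big(e(\alpha_q+\varphi)-u_q\big)-e'(\alpha_q+\varphi)v\quad\text{on }V_q,$$

which equals $u_q$ on $V_q\setminus U$.

On a bond outside $\Sigma$ with mild ends, $|\nabla\Xi|\lesssim\lambda\kappa+\delta\lambda^2$, with $\lambda$ the larger of its two end values. On every bond, $|\nabla\Xi|\lesssim\kappa+\delta+\eta1_\Sigma$. Hence

$$\|\nabla\Xi\|_1\lesssim\eta^{-2}\delta\mathcal K .$$

Let $B_n$ be the in-plane block of $\mathbf B_n$, and put $G=\nabla B_n/\varepsilon$. Then $\langle s,B_n\Xi\rangle=\langle Gs,\nabla\Xi\rangle$. The kernel of $G$ is $O((1+|x|)^{-2})$ and decays rapidly beyond $M_1$, so we may truncate it at $M_1^2$. In particular, $|Gs|\lesssim L\delta$ near $U$.

This crude bound suffices within distance $b$ of $\Sigma$. There, the sum of $|\nabla\Xi|$ is $\lesssim\eta|\Sigma|+b|\Sigma|^{1/2}\|\kappa\|$.

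At a point $x$ farther than $b$ from $\Sigma$ we use (3.11). The in-plane part of $s$ is $e'(\alpha_q)\varphi+O(P\delta^2)$ on $V_q$. So, up to $O(P\delta^2)$, the value $(Gs)_x$ is a sum of linear functionals of the angles of the $\bar X^q$.

The main functional has multiplier $Ge'(\alpha_{q(x)})$ and acts on $\bar X^{q(x)}$. We have $|Ge'(\alpha)|^2\lesssim\tilde\omega_\alpha/|k|$, and $G$ is supported in $|k|\le4/\ell$. Its coefficient vector $a$ thus satisfies $\langle a,\mathcal Q^{-1}a\rangle\lesssim1/(\beta\ell)$.

The other functionals are supported in $V_{q(x)}^c$, so they satisfy $\|a\|_1\lesssim L$ and $\|a\|\lesssim1/b$. Splitting momenta at $b^{-1/2}$ and using (3.2) gives $\langle a,\mathcal Q^{-1}a\rangle\lesssim L^2b^{-1/4}/\beta$.

Thus $|(Gs)_x|\lesssim\delta\ell^{-1/2}$ with overwhelming probability. The exceptional events contribute $o(N)$. The remaining contribution is

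$$\lesssim\beta\delta^2\ell^{-1/2}\eta^{-2}\mathcal K\le\mathcal K/L .$$

We conclude that, up to harmless errors,

$$\mathcal D_n\ge\tfrac\beta2\|K(Y(X)-s)\|^2+c\beta\|v'\|^2\ge\tfrac\beta2\sum_x\zeta_x|KY(X)|_x^2+c\beta\|v'\|^2-P\beta\delta|\mathcal Z| .\tag{3.22}$$

**5. The local part.** By Lemmas 1 and 2, for $x\in V_q\cap U$,

$$f_\ell(\theta_x)-f_\ell(\alpha_q+\varphi_x)-f_\ell'(\alpha_q+\varphi_x)v_x\ge c\lambda_x^2 .\tag{3.23}$$

At a mild site this is convexity. At a strong site, $f_\ell(\theta_x)-\min f_\ell\gtrsim\lambda_x^2\gtrsim\eta^2$, while the tangent differs from $\min f_\ell$ by $O(\delta\eta)$.

The exchange energy of a bond is $\beta\,\mathsf c(\nabla\theta)$, with $\mathsf c(t)=(1-\cos t)/2$. Since $|\nabla w|\le\min(|\nabla\theta|,4\eta)$, adding and subtracting $\mathsf c(\nabla w)$ gives

$$\mathsf c(\nabla\theta)-\mathsf c(\nabla\varphi)-\mathsf c'(\nabla\varphi)\nabla v\ge c\kappa^2 .\tag{3.24}$$

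Off $\Sigma$, the left side is exactly the contribution of the bond to $\mathcal D/\beta$. On $\Sigma$ the two differ by $O(\delta\eta)$, which is harmless.

It remains to treat $\zeta R(X)$, which need not be small. We combine it with the fraction $\zeta$ of the exchange energy of $X$ and with the first term on the right of (3.22). By (3.6), these three terms sum to

$$\beta\sum\zeta E+\beta\sum\nabla\zeta\cdot\mathcal J .$$

To the fraction $1-\zeta$ of the exchange we apply (3.24). The unmatched tangent terms are $O(\beta\delta|\mathcal Z|)$.

Now $\mathcal J$ and $E$ have order 2, and $|\nabla\zeta|\lesssim1/b$. So, up to errors $O(P\delta|\mathcal Z|)$,

$$\Big|\sum\nabla\zeta\cdot\mathcal J\Big|\le\frac Pb\sum_{\mathcal Z}\kappa^2,\qquad\sum\zeta\kappa^2\le P\sum\zeta\big(E+(v')^2\big)+\frac Pb\sum_{\mathcal Z}\kappa^2 .$$

The second bound uses the inequality in (3.6). Since $b$ exceeds every $P$, the exchange, the term $\beta\zeta R$ and $\mathcal D_n$ together give at least

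$$c\beta\sum_{x\notin\mathcal Z}\kappa_x^2+\frac\beta P\sum_{x\in\mathcal Z}\kappa_x^2,$$

up to harmless errors. Adding (3.23) and using steps 2 and 3, we obtain $\mathbb E\mathcal D\ge c\,\mathbb E\mathcal K$. This proves (3.12) and completes the induction. Proposition 4 follows. ∎

### H. Conclusion of the proof

By Proposition 4(b), the Gibbs measure is within $p_J$ of $\frac14\sum_q\mu_q^J$ in total variation, and $p_J\to0$ as $n\to\infty$. Return to the physical spins, and pass to a subsequence along which each $\mu_q^J$ converges. Call the limits $\langle\cdot\rangle_\beta^{(q)}$.

A smooth function of finitely many physical spins is a constant multiple of a local function of the new variables. By (3.9), covariances of such functions decay at least as the inverse distance, so the four limits are mixing. Their average is a Gibbs state, because the interaction is absolutely summable. Each of them is an ergodic component of this average, and hence a Gibbs state [22, Chapter 14].

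By symmetry their magnetizations are $mu_q$. To compute $m$, take $q=0$. By Proposition 4(a), $\Box(0,2M_2)$ is $0$-regular with overwhelming probability under $\mu_0^J$. On this event, Lemma 2 gives

$$1-S_0\cdot u_0=\tfrac12(m_0\theta)_0^2+\tfrac12z_0^2+O(P\delta^3).$$

Condition also on the outside of $\Box(0,M_2)$. Let $\langle a,\psi\rangle$ be either $(m_0\theta)_0$, with its negligible tail removed, or $z_0$. Its mean is $O(P\beta^{-2})$. By Lemma 3 and [20], its variance is at most $(1+o(1))\langle a,\mathcal Q^{-1}a\rangle$.

For the opposite bound, let $\tilde a$ be the restriction of $\mathcal Q^{-1}a$ to $\Box(0,M_2/4)$. The discarded part has norm $O(\beta^2/M_2)$, since the Fourier transform of $\mathcal Q^{-1}a$ has gradient $O(\beta^2)$. Integration by parts gives

$$\operatorname{Cov}(\langle a,\psi\rangle,D_{\tilde a}\mathcal H)=\langle a,\tilde a\rangle,\qquad\mathbb E(D_{\tilde a}\mathcal H)^2=\mathbb E\,D_{\tilde a}^2\mathcal H,$$

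up to boundary terms. These are $o(1/\beta)$, because the densities at $\pm\delta$ are negligible. The Cauchy–Schwarz inequality and Lemma 3 now give the matching lower bound on the variance.

As $n\to\infty$, the two values of $\langle a,\mathcal Q^{-1}a\rangle$ become

$$\int\frac{m_0^2}{\beta\tilde\omega_0+f''(0)}=\frac{1+o(1)}\beta\int\frac1{\omega_0}\qquad\text{and}\qquad\frac1\beta\int\frac1{A^\perp}.$$

The first identity follows by dominated convergence, from $\tilde\omega_0=m_0^2\omega_0$, $m_0^2\gtrsim1/\ell$ and (3.2). This proves (2.3).

Finally, by Jensen's inequality in each $\mu_q^J$, the average in (2.2) is at least $(1-p_J)\,|\mu_0^J(S_0)|^2$. Hence (2.2) follows from (2.3). ∎

## Appendix A: The constant $I$ is positive

For $\mu>0$, let $I_\mu=\int\mathsf D^2/(\varepsilon+\mu)^2$. Near the origin, $\mathsf D(k)$ is a constant times $(k_1+ik_2)^2/|k|$, plus $O(|k|^2)$. The leading part of the integrand has zero angular mean, and the remainder is $O(1/|k|)$ uniformly in $\mu$. Thus $I_\mu\to I$ as $\mu\downarrow0$.

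Let $\mathsf p_s$ be the kernel of the continuous time simple random walk on $\mathbb Z$, with rate one in each direction. Insert the representations

$$(\varepsilon+\mu)^{-2}=\int_0^\infty se^{-s(\varepsilon+\mu)}ds,\qquad|x|^{-5}=c\int_0^\infty t^{3/2}e^{-t|x|^2}dt .$$

We obtain

$$I_\mu=c^2\iiint se^{-s\mu}(tt')^{3/2}\,\mathcal C(s,t,t')\,ds\,dt\,dt',\tag{A.1}$$

$$\mathcal C=\sum_{x,y\in\mathbb Z^2}(x_1+ix_2)^2(y_1+iy_2)^2\prod_{a=1,2}e^{-tx_a^2-t'y_a^2}\,\mathsf p_s(x_a-y_a).$$

Let $(\mathsf x,\mathsf y)\in\mathbb Z^2$ have the law proportional to $e^{-t\mathsf x^2-t'\mathsf y^2}\mathsf p_s(\mathsf x-\mathsf y)$. Expanding the squares shows that $\mathcal C$ is a positive multiple of

$$\mathbb E\,\mathsf x^2\mathsf y^2-\mathbb E\,\mathsf x^2\,\mathbb E\,\mathsf y^2-2(\mathbb E\,\mathsf x\mathsf y)^2 .\tag{A.2}$$

Regev and Stephens-Davidowitz [21, Proposition 3.3] proved that (A.2) is nonnegative whenever $\mathsf x,\mathsf y$ are linear functionals of a centered Gaussian distribution on a lattice.

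Our law is a limit of such laws. Give $(\mathsf x,n_1,\dots,n_h)\in\mathbb Z^{h+1}$ the Gaussian weight

$$e^{-t\mathsf x^2-t'\mathsf y^2}\prod_i(s/h)^{n_i^2},\qquad\mathsf y=\mathsf x+\sum_in_i,$$

and let $h\to\infty$. The law of $(\mathsf x,\mathsf y)$ converges to ours, with all moments. Hence $\mathcal C\ge0$.

At $s=0$ we have $\mathcal C=\sum_x(x_1+ix_2)^4e^{-(t+t')|x|^2}$. This is strictly positive for large $t+t'$, when the four nearest neighbors dominate. By continuity, $\mathcal C>0$ on an open set. Monotone convergence in (A.1) gives $I>0$. ∎
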